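\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\cf}{{\rm cf}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\dom}{{\rm dom}}
\newcommand{\ran}{{\rm ran}}
\newcommand{\Col}{{\rm Col}}
\newcommand{\IND}{{\rm IND}}
\newcommand{\Pol}{{\rm Pol}}
\newcommand{\R}{{\rm R}}
\newcommand{\rest}{\upharpoonright}
\newcommand{\pf}{\par\noindent\emph{Proof}. \newline}
\newcommand{\qedref}[1]{\par\hfill$\square_{\ref{#1}}$\par\medskip}

\title{Ranks and polarized relations at strong limit cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shelah conjectured that if $\mu$ is a strong limit cardinal then every ordinal is its own rank with respect to all sufficiently complete filters over sets of size less than $\mu$. He asked in particular about $\mu=\beth_\omega$.
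We show that this statement is equivalent to an infinite-dimensional polarized relation, and deduce that it is independent of ZFC.
It fails at every strong limit singular cardinal unless $0^\sharp$ exists.
Relative to supercompact cardinals, it can hold at all strong limit cardinals simultaneously.
\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be an $\aleph_1$-complete filter over a set $I$.
For ordinal-valued functions on $I$, write $g<_Df$ iff $\{i\in I:g(i)<f(i)\}\in D$.
This relation is well-founded, so it has a rank function
$$
\rk_D(f)=\sup\{\rk_D(g)+1:g<_Df\}.
$$
If $\gamma$ is an ordinal then $\rk_D(\gamma)$ is the rank of the constant function with value $\gamma$.
Always $\rk_D(\gamma)\geq\gamma$, and we say that $D$ \emph{moves} $\gamma$ iff $\rk_D(\gamma)>\gamma$.
For an ultrafilter this means that the ultrapower embedding moves $\gamma$.

Galvin and Hajnal \cite{GH} introduced these ranks in order to bound powers of singular cardinals.
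Shelah's revised GCH \cite{Sh460} says, roughly, that sufficiently complete filters over sets smaller than a strong limit cardinal cannot raise a given \emph{cardinality}.
In \cite[Conjecture 0.1]{Sh938} he proposed an exact version for \emph{ordinals}.
The conjecture is that every uncountable strong limit cardinal $\mu$ satisfies the following:
\begin{itemize}
\item[$\R(\mu)$:] For every ordinal $\gamma$ there is an uncountable $\kappa<\mu$ such that no $\kappa$-complete filter over a set of size less than $\mu$ moves $\gamma$.
\end{itemize}
It is formulated over ${\rm ZF}+{\rm DC}+{\rm AC}_{<\mu}$, and the case $\mu=\beth_\omega$ is singled out as a question, open in ZFC as well.

The main result of \cite{Sh938} in this direction is the restriction of $\R(\mu)$ to ultrafilters, when $\mu$ is a limit of measurable cardinals.
In ZFC this is a relative of Kunen's lemma \cite{Ku} that an ordinal is moved by only finitely many measurable cardinals.
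Shelah also observed that the statement can fail at $\aleph_\omega$ if $\aleph_\omega$ is not a strong limit.
We know of no further progress on the conjecture.

We show that the conjecture is independent, both at $\beth_\omega$ and in its global form.
Theorem \ref{thmequiv} proves in ZFC that $\R(\mu)$ is equivalent to a polarized relation with infinitely many coordinates.
Theorem \ref{thmneg} implies that if $0^\sharp$ does not exist then $\R(\mu)$ fails at every strong limit singular $\mu$.
So the conjecture is false in $L$, already at $\aleph_\omega$.
Theorem \ref{thmpos} gives a model of $\R(\beth_\omega)$ from infinitely many supercompact cardinals, and a model of the full conjecture from a proper class of them.

The method for polarized relations parallels that of Garti \cite{Ga}.
One principle underlies both his lifting argument \cite[Claim 3.2]{Ga} and his arguments with measures \cite[Theorems 4.1 and 4.3]{Ga}.
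A point of the large coordinate induces one of only a few patterns on the small coordinates, so one pattern can be fixed on a large set, and the problem drops by one dimension.
We apply this principle to infinitely many coordinates at once.
There are no measures below $\beth_\omega$, so the pattern is selected by an independent sequence in Theorem \ref{thmequiv}, and by a winning strategy in Claim \ref{clmgame}.

Several other ingredients have a history.
Independent sequences and their bearing on the revised GCH come from \cite{Sh513}, and Claim \ref{clmmoved} is in the spirit of that paper.
Its converse, Claim \ref{clmtree}, is the step that refutes the conjecture.
The use of condensation against free sets is due to Devlin and Paris \cite{DP}.
Winning strategies after a Levy collapse go back to Laver and to Galvin, Jech and Magidor \cite{GJM}, and Shelah \cite{Sh80} used collapsed measurable cardinals to obtain free subsets of $\aleph_\omega$.
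For polarized relations with infinitely many coordinates see also \cite{DT}.

We work in ZFC.
Filters are proper, and strong limit cardinals are uncountable.
A set is \emph{$D$-positive} iff its complement is not in $D$, and is \emph{$D$-null} otherwise.
The collection of $D$-positive sets is $D^+$.
Background on constructibility, large cardinals and product forcing can be found in \cite{Je}.

\section{Between ranks and colorings}

In this section we translate $\R(\mu)$ into a partition relation.
The translation passes through a variant of the independence property of \cite{Sh513}.

\begin{definition}
\label{defind} Independent transversals. \newline
Let $\theta$ be a limit ordinal and let $\bar D=\langle D_\xi:\xi<\theta\rangle$, where $D_\xi$ is an $\aleph_1$-complete filter over $I_\xi$.
\begin{enumerate}
\item[$(\aleph)$] A \emph{transversal} is a function $s$ such that $\dom(s)\subseteq\theta$ and $s(\xi)\in I_\xi$ for $\xi\in\dom(s)$. It lies \emph{above} $\xi$ iff $\dom(s)\subseteq(\xi,\theta)$. In that case, for $i\in I_\xi$ we write $(\xi,i)^\frown s$ for $\{(\xi,i)\}\cup s$.
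\item[$(\beth)$] A \emph{test} $F$ assigns a set $F_\xi(s)\in D_\xi$ to every $\xi<\theta$ and every finite transversal $s$ above $\xi$, including the empty one.
\item[$(\gimel)$] A transversal $t$ is \emph{$F$-independent} iff $t(\xi)\in F_\xi(t\rest u)$ whenever $\xi\in\dom(t)$ and $u\subseteq\dom(t)\setminus(\xi+1)$ is finite.
\item[$(\daleth)$] $\IND(\bar D)$ says that for every test $F$ there is an infinite $F$-independent transversal.
\end{enumerate}
\end{definition}

Restrictions of independent transversals are independent.
Hence an infinite independent transversal can always be taken with a domain of order type $\omega$.
We order finite transversals by end-extension.

\begin{claim}
\label{clmmoved} If one ordinal $\gamma$ is moved by $D_\xi$ for every $\xi<\theta$, then $\IND(\bar D)$ fails.
\end{claim}

\pf
Let $S$ be the set of finite strictly decreasing sequences of ordinals below $\gamma$.
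For each $\xi$ choose functions $f^\xi_\sigma$ on $I_\xi$, for $\sigma\in S$, by recursion on the length of $\sigma$, so that:
\begin{enumerate}
\item[$(a)$] $f^\xi_\varnothing<_{D_\xi}\gamma$ and $\rk_{D_\xi}(f^\xi_\varnothing)\geq\gamma$.
\item[$(b)$] If $\sigma^\frown\langle x\rangle\in S$ then $f^\xi_{\sigma^\frown\langle x\rangle}<_{D_\xi}f^\xi_\sigma$ and $\rk_{D_\xi}(f^\xi_{\sigma^\frown\langle x\rangle})\geq x$.
\end{enumerate}
Clause $(a)$ is possible because $D_\xi$ moves $\gamma$.
Clause $(b)$ is possible because $\rk_{D_\xi}(f^\xi_\sigma)>x$.

By recursion on $|s|$ we declare some finite transversals $s$ to be \emph{good}, and attach to each of them a sequence $\sigma(s)\in S$ of length $|s|$.
The empty transversal is good, and $\sigma(\varnothing)=\varnothing$.
The transversal $(\xi,i)^\frown s$ is good iff $s$ is good and the sequence
$$
\langle f^\xi_{\sigma(s)\rest k}(i):k\leq|s|\rangle
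$$
belongs to $S$.
In that case this sequence is $\sigma((\xi,i)^\frown s)$.

Suppose that $s$ is an initial segment of $t$ and both are good.
Then $\sigma(s)$ is an initial segment of $\sigma(t)$.
This follows by induction on $|s|$, upon removing the first point from both.

If $s$ is good and lies above $\xi$, let $F_\xi(s)$ be the set of $i\in I_\xi$ for which $(\xi,i)^\frown s$ is good.
This set is in $D_\xi$ by $(a)$ and $(b)$.
If $s$ is not good, let $F_\xi(s)=I_\xi$.
By induction on the size, every finite $F$-independent transversal is good.
So if $t$ were infinite and $F$-independent, the sequences $\sigma(s)$ for the finite initial segments $s$ of $t$ would unite to an infinite decreasing sequence of ordinals.
\qedref{clmmoved}

For the converse we use the rank of the tree of finite independent transversals.
Almost every point of $I_\xi$ can be placed in front of a given node above $\xi$.
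As a result, a copy of the tree appears below a single function on $I_\xi$.

\begin{claim}
\label{clmtree} Assume that $\IND(\bar D)$ fails, and let $\lambda=\sum_{\xi<\theta}|I_\xi|$. \newline
Then there is $\gamma<\lambda^+$ which is moved by $D_\xi$ for all sufficiently large $\xi<\theta$.
\end{claim}

\pf
Fix a test $F$ with no infinite independent transversal.
Let $T$ be the set of finite $F$-independent transversals, so $|T|\leq\lambda$.
The union of an infinite branch of $T$ would be independent, hence $T$ has no infinite branch.
For a nonempty $s\in T$ define
$$
r(s)=\sup\{r(s')+1:s'\in T\text{ properly end-extends }s\}.
$$
Let $T_\xi=\{s\in T:\dom(s)\subseteq[\xi,\theta)\}$ and
$$
\gamma_\xi=\sup\{r(s)+1:\varnothing\neq s\in T_\xi\}<\lambda^+.
$$
The sequence $\langle\gamma_\xi:\xi<\theta\rangle$ is non-increasing.
So there are $\xi_0$ and $\gamma$ such that $\gamma_\xi=\gamma$ for every $\xi\geq\xi_0$.

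Fix $\xi\geq\xi_0$.
For $s\in T_{\xi+1}$, possibly empty, let
$$
A_s=\{i\in I_\xi:(\xi,i)^\frown s\in T\}=\bigcap_{u\subseteq\dom(s)}F_\xi(s\rest u)\in D_\xi.
$$
Define $f_s(i)=r((\xi,i)^\frown s)$ for $i\in A_s$, and $f_s(i)=0$ otherwise.
If $s'\in T_{\xi+1}$ properly end-extends $s$, then $A_{s'}\subseteq A_s$ and $f_{s'}(i)<f_s(i)$ for every $i\in A_{s'}$.
Thus $f_{s'}<_{D_\xi}f_s$.

By induction on $r(s)$ we get $\rk_{D_\xi}(f_s)\geq r(s)$ for every nonempty $s\in T_{\xi+1}$.
Consequently $\rk_{D_\xi}(f_\varnothing)\geq\gamma_{\xi+1}=\gamma$.
On the other hand, $f_\varnothing(i)<\gamma_\xi=\gamma$ for every $i\in A_\varnothing$.
Therefore $\rk_{D_\xi}(\gamma)>\rk_{D_\xi}(f_\varnothing)\geq\gamma$.
\qedref{clmtree}

We turn to the partition relation.

\begin{definition}
\label{defpol} Systems and their polarized relation. \newline
Let $\bar D$ be as in Definition \ref{defind}.
\begin{enumerate}
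\item[$(\aleph)$] $\Pol(\bar D)$ says that for every coloring $c$ of the finite transversals with two colors there are an infinite $w\subseteq\theta$ and sets $H_\xi\in D_\xi^+$ for $\xi\in w$, such that $c$ is constant on $\prod_{\xi\in u}H_\xi$ for each finite $u\subseteq w$. The color may depend on $u$.
\item[$(\beth)$] For a strong limit cardinal $\mu$, we call $\bar D$ a \emph{$\mu$-system} iff $\theta=\cf(\mu)$, each $I_\xi$ has size less than $\mu$, and for every $\kappa<\mu$ the filter $D_\xi$ is $\kappa$-complete for all sufficiently large $\xi$.
\end{enumerate}
\end{definition}

If an infinite subsequence of $\bar D$ satisfies $\Pol$, then so does $\bar D$.

\begin{theorem}
\label{thmequiv} For a strong limit cardinal $\mu$ the following are equivalent:
\begin{enumerate}
\item[$(\aleph)$] $\R(\mu)$.
\item[$(\beth)$] $\R(\mu)$ restricted to ordinals $\gamma<\mu^+$.
\item[$(\gimel)$] $\IND(\bar D)$ holds for every $\mu$-system $\bar D$.
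\item[$(\daleth)$] $\Pol(\bar D)$ holds for every $\mu$-system $\bar D$.
\end{enumerate}
\end{theorem}

\pf
Clearly $(\aleph)$ implies $(\beth)$, and $(\beth)$ implies $(\gimel)$ by Claim \ref{clmtree}.
If $\gamma$ is a counterexample to $\R(\mu)$, then we can choose a $\mu$-system all of whose filters move $\gamma$.
Hence $(\gimel)$ implies $(\aleph)$ by Claim \ref{clmmoved}.

Assume $(\daleth)$, and let $F$ be a test for a $\mu$-system $\bar D$.
Give $(\xi,i)^\frown s$ the color $0$ if $i\in F_\xi(s)$, and the color $1$ otherwise.
Let $w$ and $\langle H_\xi:\xi\in w\rangle$ be provided by $\Pol(\bar D)$.
A positive set $H_\xi$ meets every $F_\xi(s)$.
So for each nonempty finite $u\subseteq w$ the color $0$ occurs on $\prod_{\xi\in u}H_\xi$, and hence it is the only color there.
It follows that every member of $\prod_{\xi\in w}H_\xi$ is $F$-independent, which proves $(\gimel)$.

It remains to derive $(\daleth)$ from $(\gimel)$.
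Let $\bar D$ be a $\mu$-system and let $c$ be a coloring.
Since $\mu$ is a strong limit, we can pass to a cofinal subsequence and assume that there are infinite cardinals $\lambda_\xi<\mu$ tending to $\mu$ such that
$$
\sum_{\zeta<\xi}|I_\zeta|\leq\lambda_\xi\quad\text{and}\quad D_\xi\text{ is }\nu_\xi^+\text{-complete, where }\nu_\xi=2^{\lambda_\xi}.
$$
Let $P_\xi$ be the set of finite transversals with domain included in $\xi$, so $|P_\xi|\leq\lambda_\xi$.
For a finite transversal $s$ above $\xi$, define an equivalence relation $E^s_\xi$ on $I_\xi$ by
$$
i\mathrel{E^s_\xi}i'\iff\forall p\in P_\xi\ \big[c(p\cup(\xi,i)^\frown s)=c(p\cup(\xi,i')^\frown s)\big].
$$
It has at most $\nu_\xi$ classes.

We want a point of $I_\xi$ whose class remains positive after countably many of these relations are intersected.
A test handles only finitely much information at a time, so we apply $(\gimel)$ to a larger system.

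Let $\mathcal{E}_\xi$ be the set of all equivalence relations on $I_\xi$ with at most $\nu_\xi$ classes.
Let $I'_\xi$ be the set of pairs $(x,i)\in[\mathcal{E}_\xi]^{\leq\nu_\xi}\times I_\xi$ such that, for every nonempty countable $y\subseteq x$, the class of $i$ under $\bigcap y$ is $D_\xi$-positive.
Notice that $|I'_\xi|<\mu$.

Every $x\in[\mathcal{E}_\xi]^{\leq\nu_\xi}$ occurs in such a pair.
Indeed, since $\nu_\xi^{\aleph_0}=\nu_\xi$, there are at most $\nu_\xi$ sets $y$, and each $\bigcap y$ has at most $\nu_\xi$ classes.
The union of all the null classes is therefore null, and any $i$ outside this union will do.
Hence the sets
$$
\{(x,i)\in I'_\xi:x_0\subseteq x\},\qquad x_0\in[\mathcal{E}_\xi]^{\leq\nu_\xi},
$$
generate a proper $\nu_\xi^+$-complete filter $D'_\xi$, and $\bar D'=\langle D'_\xi:\xi<\cf(\mu)\rangle$ is a $\mu$-system.

Given a finite transversal $s'$ of $\bar D'$ above $\xi$, let $s$ be the transversal of $\bar D$ formed by its second coordinates, and put
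$$
F_\xi(s')=\{(x,i)\in I'_\xi:E^s_\xi\in x\}.
$$
By $(\gimel)$ there is an $F$-independent transversal $\langle(x_\xi,t(\xi)):\xi\in w\rangle$ with $w$ of order type $\omega$.
For $\xi\in w$ let
$$
y_\xi=\{E^{t\rest u}_\xi:u\subseteq w\setminus(\xi+1)\text{ is finite}\}.
$$
By independence, $y_\xi$ is a countable subset of $x_\xi$.
So the class $H_\xi$ of $t(\xi)$ under $\bigcap y_\xi$ is $D_\xi$-positive.

Finally, let $u\subseteq w$ be finite and let $s\in\prod_{\xi\in u}H_\xi$.
Replace the values $s(\xi)$ by $t(\xi)$ one at a time, from the largest $\xi\in u$ down.
When we reach $\xi$, the part above $\xi$ is already $t\rest v$, where $v=u\setminus(\xi+1)$.
Since $s(\xi)\mathrel{E^{t\rest v}_\xi}t(\xi)$, the replacement does not change the color.
Hence $c(s)=c(t\rest u)$, as required.
\qedref{thmequiv}

\section{Failure without sharps}

In this section we prove the negative direction.
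The filters involved are the simplest ones available.
For a regular cardinal $\rho$, let $D^{\rm bd}_\rho$ be the filter of co-bounded subsets of $\rho$.

We use two theorems about $L$, both in \cite{Je}.
By condensation, an elementary submodel of $L_{\mu^+}$ is isomorphic to some $L_\beta$.
By Jensen's covering theorem, if $0^\sharp$ does not exist then every set of ordinals $X$ is included in some $Y\in L$ with $|Y|\leq|X|+\aleph_1$.

\begin{theorem}
\label{thmneg} Assume that $0^\sharp$ does not exist. \newline
Let $\mu$ be singular, and let $\langle\rho_\xi:\xi<\cf(\mu)\rangle$ be an increasing sequence of uncountable regular cardinals with limit $\mu$.
Then there is $\gamma<\mu^+$ which is moved by $D^{\rm bd}_{\rho_\xi}$ for all sufficiently large $\xi$.
\end{theorem}

\pf
By covering, there is $Y\in L$ such that $\{\rho_\xi:\xi<\cf(\mu)\}\subseteq Y\subseteq\mu$ and $|Y|<\mu$.
Notice that $Y\in L_{\mu^+}$.
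After omitting an initial segment of the sequence, we may assume that $|Y|<\rho_0$.

For $Z\subseteq\mu$, let $N(Z)$ be the set of elements of $L_{\mu^+}$ which are definable in $L_{\mu^+}$ from parameters in $Z\cup Y\cup\{Y\}$.
Then $N(Z)\prec L_{\mu^+}$, and $|N(Z)|<\rho_0$ if $Z$ is finite.
So we can define a test for $\langle D^{\rm bd}_{\rho_\xi}:\xi<\cf(\mu)\rangle$ by
$$
F_\xi(s)=\{i<\rho_\xi:N(\ran(s))\cap\rho_\xi\subseteq i\}.
$$
By Claim \ref{clmtree}, it suffices to show that there is no infinite $F$-independent transversal.

Suppose that $t$ is one, with domain $\{\xi_0<\xi_1<\dots\}$.
Write $i_n=t(\xi_n)$ and $N_n=N(\{i_k:k\geq n\})$.
Then $N_{n+1}\subseteq N_n$ and $i_n\in N_n\cap\rho_{\xi_n}$.
Each element of $N_{n+1}$ is defined from finitely many parameters, so independence gives
$$
N_{n+1}\cap\rho_{\xi_n}\subseteq i_n.\eqno(\ast)
$$

By condensation, $N_n\cong L_{\beta_n}$, where $\beta_n$ is the order type of the ordinals of $N_n$.
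Let $\varepsilon_n$ be the order type of $\{z\in N_n:z<_LY\}$ under $<_L$.
Both $\langle\beta_n:n\in\omega\rangle$ and $\langle\varepsilon_n:n\in\omega\rangle$ are non-increasing.
Fix $n$ such that $\beta_n=\beta_{n+1}$ and $\varepsilon_n=\varepsilon_{n+1}$.

By the first equality there is an $\in$-isomorphism $j:N_n\rightarrow N_{n+1}$.
It preserves $<_L$, so the second equality gives $j(Y)=Y$.
Since $Y$ is included in both models, $j\rest Y$ is an order automorphism of $Y$, and hence it is the identity.
In particular $j(\rho_{\xi_n})=\rho_{\xi_n}$.

Therefore $j$ maps $N_n\cap\rho_{\xi_n}$ in an order-preserving way onto $N_{n+1}\cap\rho_{\xi_n}$.
By $(\ast)$, the latter set is included in $N_n\cap i_n$, which is a proper initial segment of $N_n\cap\rho_{\xi_n}$.
No well-ordering embeds into one of its proper initial segments, so we have reached a contradiction.
\qedref{thmneg}

The filter $D^{\rm bd}_\rho$ is $\rho$-complete, so we obtain:

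\begin{corollary}
\label{corneg} If $\R(\mu)$ holds for even one strong limit singular cardinal $\mu$, then $0^\sharp$ exists.
In particular, $\R(\beth_\omega)$ fails in $L$.
\end{corollary}
\qedref{corneg}

Ranks can only grow when the filter is enlarged.
So the ordinal $\gamma$ of Theorem \ref{thmneg} is also moved by the club filter of $\rho_\xi$, for all sufficiently large $\xi$.

At $\aleph_\omega$ the lower bound can be raised.
A subset $X$ of an algebra is \emph{free} iff no $x\in X$ belongs to the subalgebra generated by $X\setminus\{x\}$.
Koepke \cite{Ko} proved that if every algebra on $\aleph_\omega$ with countably many operations has an infinite free subset, then there is an inner model with a measurable cardinal.

\begin{proposition}
\label{propmeas} If $\aleph_\omega$ is a strong limit and $\R(\aleph_\omega)$ holds, then there is an inner model with a measurable cardinal.
\end{proposition}

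\pf
Fix an algebra on $\aleph_\omega$ with countably many operations.
Consider the $\aleph_\omega$-system $\langle D^{\rm bd}_{\omega_{n+1}}:n\in\omega\rangle$.
Let $F_n(s)$ be the set of $i<\omega_{n+1}$ outside the subalgebra generated by $\omega_n\cup\ran(s)$.
This subalgebra has size $\aleph_n$, so $F$ is a test.
By Theorem \ref{thmequiv} there is an infinite $F$-independent transversal $t$.
If $m<n$ are in $\dom(t)$ then $t(m)<\omega_n$.
Hence $t(n)$ is not generated by the values of $t$ at the other coordinates.
So $\ran(t)$ is infinite and free, and Koepke's theorem applies.
\qedref{propmeas}

\section{Games instead of measures}

In this section we prove the positive direction by establishing the polarized relation.
The arguments of \cite[Section 4]{Ga} ask a measure to select one piece of a partition.
We need only countably many such selections at each coordinate, and for this a strategy is enough.

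\begin{definition}
\label{defgame} The cut and choose game. \newline
Let $D$ be a filter over $I$ and let $\nu$ be a cardinal.
The game $\mathcal{G}(D,\nu)$ has $\omega$ rounds.
In round $n$, Cut plays a function $e_n:I\rightarrow\nu$ and Choose answers with an ordinal $\varepsilon_n<\nu$.
Choose wins iff the \emph{outcome} $\{i\in I:\forall n\ e_n(i)=\varepsilon_n\}$ is $D$-positive.
\end{definition}

Cut may equally well use any set of size at most $\nu$ as the range of a move.

\begin{claim}
\label{clmgame} Assume that for every $n\in\omega$:
\begin{enumerate}
\item[$(a)$] $D_n$ is an $\aleph_1$-complete filter over $I_n$.
\item[$(b)$] $\lambda_n$ is infinite and $\sum_{m<n}|I_m|\leq\lambda_n$.
\item[$(c)$] Choose has a winning strategy in $\mathcal{G}(D_n,2^{\lambda_n})$.
\end{enumerate}
Then $\Pol(\langle D_n:n\in\omega\rangle)$ holds, even with $w=\omega$.
\end{claim}

\pf
Let $c$ be a coloring.
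We run the games $\mathcal{G}(D_n,2^{\lambda_n})$ side by side, and Choose follows a winning strategy in each of them.
List the nonempty finite subsets of $\omega$ in order type $\omega$, and treat them one after the other.

Suppose that it is the turn of $u=\{n_0<\dots<n_{k-1}\}$.
We define colorings $c_\ell:\prod_{m<\ell}I_{n_m}\rightarrow2$ by downward recursion on $\ell\leq k$.
Let $c_k$ be the restriction of $c$ to $\prod_{m<k}I_{n_m}$.
Given $c_{\ell+1}$, each $i\in I_{n_\ell}$ induces the pattern $c_{\ell+1}(\cdot,i)$ on $\prod_{m<\ell}I_{n_m}$.
By $(b)$ there are at most $2^{\lambda_{n_\ell}}$ patterns.
Cut plays $i\mapsto c_{\ell+1}(\cdot,i)$ as the next move in the game of $D_{n_\ell}$, and we let $c_\ell$ be the pattern which Choose selects.
The last function $c_0$ is just a single color.

At the end, each game has lasted exactly $\omega$ rounds.
Let $H_n\in D_n^+$ be the outcome of the game of $D_n$.
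If $u$ is as above and $i_\ell\in H_{n_\ell}$ for $\ell<k$, then
$$
c_k(i_0,\dots,i_{k-1})=c_{k-1}(i_0,\dots,i_{k-2})=\dots=c_0.
$$
So $c$ is constant on $\prod_{n\in u}H_n$.
\qedref{clmgame}

\begin{corollary}
\label{corgame} Let $\mu$ be a strong limit cardinal.
Assume that there are unboundedly many $\kappa<\mu$ with the following property: Choose has a winning strategy in $\mathcal{G}(D,\nu)$ whenever $\nu<\kappa$ and $D$ is a $\kappa$-complete filter over a set of size less than $\mu$.
Then $\R(\mu)$ holds.
\end{corollary}

\pf
Given a $\mu$-system $\bar D$, choose $\xi_0<\xi_1<\dots$ by recursion.
At step $n$ let $\lambda_n=\aleph_0+\sum_{m<n}|I_{\xi_m}|$.
Take $\kappa\in(2^{\lambda_n},\mu)$ with the stated property, and take $\xi_n$ so large that $D_{\xi_n}$ is $\kappa$-complete.
By Claim \ref{clmgame} this subsequence satisfies $\Pol$, and hence so does $\bar D$.
Now apply Theorem \ref{thmequiv}.
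\qedref{corgame}

The assumption holds if $\mu$ is a limit of strongly compact cardinals, since Choose can follow a $\kappa$-complete ultrafilter which extends $D$.
To bring it down to accessible cardinals we use a preparation theorem of Apter \cite{Ap}, which extends a theorem of Laver \cite{La}.
It provides a generic extension in which every supercompact cardinal $\kappa$ of the ground model is supercompact, and remains so after any $\kappa$-directed closed set forcing.

\begin{theorem}
\label{thmpos} The positive direction.
\begin{enumerate}
\item[$(\aleph)$] If there are infinitely many supercompact cardinals, then in some generic extension $\aleph_\omega=\beth_\omega$ and $\R(\aleph_\omega)$ holds.
\item[$(\beth)$] If there is a proper class of supercompact cardinals, then in some class generic extension $\R(\mu)$ holds for every strong limit cardinal $\mu$.
\end{enumerate}
\end{theorem}

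\pf
We prove both parts together.
Let $\Omega=\omega$ for part $(\aleph)$ and $\Omega={\rm Ord}$ for part $(\beth)$.
After Apter's preparation, fix indestructible supercompact cardinals $\langle\kappa_\xi:\xi\in\Omega\rangle$ such that $\kappa_\xi>\sup_{\zeta<\xi}\kappa_\zeta$ for every $\xi$.
Let $\tau_0=\omega_1$, and let $\tau_\xi=(\sup_{\zeta<\xi}\kappa_\zeta)^+$ for $\xi>0$.
Define
$$
\mathbb{P}=\prod_{\xi\in\Omega}\Col(\tau_\xi,{<}\kappa_\xi),
$$
where arbitrary sets are allowed as supports.
Let $G\subseteq\mathbb{P}$ be generic over $V$.

For each $\xi$ we have $\mathbb{P}\cong\mathbb{P}_{\leq\xi}\times\mathbb{P}_{>\xi}$.
Since $\mathbb{P}_{<\xi}\in V_{\kappa_\xi}$, the first factor has size $\kappa_\xi$ and is $\kappa_\xi$-cc.
The second factor is $\kappa_\xi^+$-directed closed.
Both factors are $\aleph_1$-closed.
By Easton's analysis of such products (see \cite[Chapter 15]{Je}), $V[G]$ is a model of ZFC, and every $\kappa_\xi$-sequence of ordinals in $V[G]$ belongs to $V[G_{\leq\xi}]$.

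It follows that in $V[G]$ we have $\kappa_\xi=|\tau_\xi|^+$ and $2^{\kappa_\xi}<\kappa_{\xi+1}$.
In part $(\aleph)$ this gives $\sup_n\kappa_n=\aleph_\omega=\beth_\omega$.
In part $(\beth)$ it shows that every uncountable limit cardinal is a limit of cardinals $\kappa_\xi$, because the intervals $[\tau_\xi,\kappa_\xi]$ contain no limit cardinals of $V[G]$.

By Corollary \ref{corgame}, it is now enough to prove the following in $V[G]$.
Suppose that $\kappa=\kappa_\xi$, that $\nu<\kappa$, and that $D$ is a $\kappa$-complete filter over an ordinal $I$ which is below some $\kappa_\zeta$.
Then Choose has a winning strategy in $\mathcal{G}(D,\nu)$.

Choose $\eta>\xi$ so large that $V[G_{\leq\eta}]$ contains $D$, every subset of $I$, and every play of the game in $V[G]$.
It suffices to find the strategy in $V[G_{\leq\eta}]$.
Write this model as $W[K]$, where $W=V[G_{(\xi,\eta]}]$ and $K=G_{\leq\xi}$.
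By indestructibility, $\kappa$ is supercompact in $W$.
Also $W$ and $V$ have the same $V_\kappa$, so the equality $\mathbb{P}_{\leq\xi}=\mathbb{P}_{<\xi}\times\Col(\tau_\xi,{<}\kappa)$ holds in $W$ as well.

In $W[K]$, fix a cardinal $\chi\geq\kappa$ and a surjection $d:\chi\rightarrow D$.
In $W$, let $j:W\rightarrow M$ be a $\chi$-supercompactness embedding with critical point $\kappa$ and $j(\kappa)>\chi$.
Then
$$
j(\mathbb{P}_{\leq\xi})\cong\mathbb{P}_{\leq\xi}\times\mathbb{Q},\qquad\text{where }\mathbb{Q}=\Col(\tau_\xi,[\kappa,j(\kappa)))^M,
$$
and $j$ fixes every condition of $\mathbb{P}_{\leq\xi}$.
The forcing $\mathbb{Q}$ is $\aleph_1$-closed in $W$, by the closure of $M$.
It remains $\aleph_1$-closed in $W[K]$, because $K$ adds no $\omega$-sequences.

If $K'\subseteq\mathbb{Q}$ is generic over $W[K]$, then $j$ lifts to an elementary embedding $j:W[K]\rightarrow M[K][K']$.
Since $j\rest\chi\in M$, the sequence $\langle j(d)(j(\alpha)):\alpha<\chi\rangle$ belongs to $M[K][K']$.
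This sequence enumerates $\{j(A):A\in D\}$.
The filter $j(D)$ is $j(\kappa)$-complete in $M[K][K']$ and $\chi<j(\kappa)$, so there is a point
$$
a\in\bigcap\{j(A):A\in D\}.
$$
In $W[K]$, fix a $\mathbb{Q}$-name $\dot a$ for such a point.

We describe the strategy of Choose in $W[K]$.
During the play she builds a sequence of stronger and stronger conditions $q_n\in\mathbb{Q}$.
When Cut plays $e_n:I\rightarrow\nu$, it is forced that $j(e_n)(\dot a)<j(\nu)=\nu$.
She extends her previous condition to some $q_n$ which forces $j(e_n)(\dot a)=\varepsilon_n$ for a specific $\varepsilon_n<\nu$, and she answers with $\varepsilon_n$.

Let $H$ be the outcome of such a play, and let $q$ be stronger than every $q_n$.
Take a generic $K'$ which contains $q$.
The play is an $\omega$-sequence in $W[K]$, and $j$ fixes each $\varepsilon_n$, so
$$
j(H)=\{i\in j(I):\forall n\ j(e_n)(i)=\varepsilon_n\}.
$$
Hence $a\in j(H)$.
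If $I\setminus H$ were in $D$, we would also have $a\in j(I\setminus H)$, which is impossible.
Thus $H\in D^+$, and the strategy is winning.
\qedref{thmpos}

Every model of ZFC satisfies ${\rm ZF}+{\rm DC}+{\rm AC}_{<\mu}$, so Corollary \ref{corneg} and Theorem \ref{thmpos} apply to the original formulation as well.

\begin{corollary}
\label{cormain} If ZF is consistent, then Shelah's conjecture is not provable in ZFC, even for $\mu=\beth_\omega$.
If a proper class of supercompact cardinals is consistent with ZFC, then so is the conjecture for all strong limit cardinals.
\end{corollary}
\qedref{cormain}

Our bounds on the consistency strength are far apart.
For a strong limit $\aleph_\omega$, they are one measurable cardinal from below and infinitely many supercompact cardinals from above.

\begin{question}
\label{qstrength} What is the consistency strength of $\R(\beth_\omega)$?
Does it imply that there is an inner model with a Woodin cardinal?
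\end{question}

\begin{thebibliography}{99}

\bibitem{Ap}
Arthur W. Apter, \emph{Laver indestructibility and the class of compact cardinals}, J. Symbolic Logic \textbf{63} (1998), 149--157.

\bibitem{DP}
Keith J. Devlin and Jeff B. Paris, \emph{More on the free subset problem}, Ann. Math. Logic \textbf{5} (1973), 327--336.

\bibitem{DT}
Carlos A. Di Prisco and Stevo Todor\v{c}evi\'{c}, \emph{A cardinal defined by a polarized partition relation}, Israel J. Math. \textbf{109} (1999), 41--52.

\bibitem{GH}
Fred Galvin and Andr\'{a}s Hajnal, \emph{Inequalities for cardinal powers}, Ann. of Math. (2) \textbf{101} (1975), 491--498.

\bibitem{GJM}
Fred Galvin, Thomas Jech, and Menachem Magidor, \emph{An ideal game}, J. Symbolic Logic \textbf{43} (1978), 284--292.

\bibitem{Ga}
Shimon Garti, \emph{Polarized relations at singulars over successors}, arXiv preprint, 2019.

\bibitem{Je}
Thomas Jech, \emph{Set theory}, third millennium ed., Springer, Berlin, 2003.

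\bibitem{Ko}
Peter Koepke, \emph{The consistency strength of the free-subset property for $\omega_\omega$}, J. Symbolic Logic \textbf{49} (1984), 1198--1204.

\bibitem{Ku}
Kenneth Kunen, \emph{A model for the negation of the axiom of choice}, Cambridge Summer School in Mathematical Logic, Lecture Notes in Math., vol. 337, Springer, Berlin, 1973, pp. 489--494.

\bibitem{La}
Richard Laver, \emph{Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing}, Israel J. Math. \textbf{29} (1978), 385--388.

\bibitem{Sh80}
Saharon Shelah, \emph{Independence of strong partition relation for small cardinals, and the free-subset problem}, J. Symbolic Logic \textbf{45} (1980), 505--509.

\bibitem{Sh460}
Saharon Shelah, \emph{The generalized continuum hypothesis revisited}, Israel J. Math. \textbf{116} (2000), 285--321.

\bibitem{Sh513}
Saharon Shelah, \emph{PCF and infinite free subsets in an algebra}, Arch. Math. Logic \textbf{41} (2002), 321--359; arXiv:math/9807177.

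\bibitem{Sh938}
Saharon Shelah, \emph{PCF arithmetic without and with choice}, Israel J. Math. \textbf{191} (2012), 1--40; arXiv:0905.3021.

\end{thebibliography}

\end{document}
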